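\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheoremstyle{st}{6pt}{6pt}{\itshape}{}{\bfseries}{:}{.7em}{}
\theoremstyle{st}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\eps}{\varepsilon}

\title{\bf Conformal Invariance of\\ Non-Integrable Dense Polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Solvable critical dense polymers is expected to describe the whole dense phase of planar polymers. In geometric terms, a supercritical self-avoiding walk should converge to the space-filling curve $\SLE_8$. We prove this on the square lattice, at every supercritical fugacity, in the presence of an arbitrarily weak quenched random medium. The medium gives an independent energy to each finite directed piece of the walk. The convergence holds in every Lipschitz Jordan domain, for almost every medium, and the number of monomers becomes proportional to area. Without the medium, we obtain the same conclusion whenever there is no first-order transition, and unconditionally on the Manhattan lattice at fugacities $x\ge7$. The proof writes the polymer as a mixture of inhomogeneous solvable polymers and homogenizes them. Isotropy comes from uniqueness of the dense phase, which we prove by an Aizenman--Wehr argument in the random medium and by a coupling on the Manhattan lattice.
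\end{abstract}

\tableofcontents

\section{Introduction}

A flexible polymer confined to a surface is modelled by a self-avoiding walk on a planar lattice, with a fugacity $x$ for each monomer. The critical fugacity $x_c$ is the inverse of the connective constant. For $x>x_c$ the polymer is dense, covering a positive fraction of its container. Duplantier and Saleur~\cite{DS} predicted that this entire phase is critical and is governed by a single conformal field theory of central charge $-2$. The geometric form of the prediction is that the polymer converges to the Schramm--Loewner curve $\SLE_8$ for every $x>x_c$. It was stated for the hexagonal lattice by Smirnov~\cite[Conjecture~3]{Smirnov}.

Much of the evidence comes from one model, in which the polymer leaves no vacancies. It appeared as the Hamiltonian walk on the Manhattan lattice~\cite{Kasteleyn,DD}, and is known in its Yang--Baxter form as solvable critical dense polymers~\cite{PR}. Pearce, Rasmussen and Villani~\cite{PRV} extracted from its transfer matrices the central charge $-2$ and an infinite Kac table of conformal weights. The polymer is the contour of a uniform spanning tree, and Lawler, Schramm and Werner~\cite{LSW} proved that it converges to $\SLE_8$. The link with logarithmic correlation functions is developed in~\cite{LPW}. These results use the free-fermion structure of the model, and their relevance to other polymers rests on universality.

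For the ordinary self-avoiding walk, the main published result is due to Duminil-Copin, Kozma and Yadin~\cite{DKY}: when $x>x_c$, the holes left by the walk have at most logarithmic size. A related result for interacting polygons is in~\cite{BST}. Loop-erased walks and spanning trees are known to be universal with respect to the underlying graph~\cite{YY,BLR}, and random walks have been homogenized on very general planar graphs~\cite{GMS}. Universality with respect to interactions is usually approached by perturbation theory, as for dimers in~\cite{GMT}.

In this paper we prove convergence to chordal $\SLE_8$ for the square-lattice self-avoiding walk at every $x>x_c$, provided the walk is placed in a quenched random medium, however weak. The medium serves only to rule out coexistence of dense phases. For the walk without disorder, we prove that a first-order transition is the only possible obstruction, but we do not exclude it. We do exclude coexistence, without any disorder, for the self-avoiding walk on the Manhattan lattice with $x\ge7$. This is the solvable model with vacancies allowed.

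Section~\ref{s:models} defines the models. Section~\ref{s:results} states the theorems and a convergence criterion for solvable polymers with inhomogeneous weights. In Section~\ref{s:reduction} we show that a supercritical self-avoiding walk is a mixture of such polymers. Section~\ref{s:unique} proves uniqueness of the dense phase and deduces the theorems. Section~\ref{s:concl} discusses what remains open. The local surgeries are carried out in Appendix~\ref{a:surgery}, and the criterion is proved in Appendix~\ref{a:criterion}.

\section{Lattice Models}\label{s:models}

\subsection{Domains}

The points of $\Z^2$ are called \emph{white} sites and the centres of its plaquettes \emph{black} sites. Nearest neighbours of the same colour are joined by bonds. A \emph{tile} is a tilted square whose diagonals are a black bond and a white bond. We use the maximum norm, so the ball $B(z,r)$ is a square. Constants $c,C>0$ may change from line to line and never depend on the scale $n$, which is always taken large.

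Fix a bounded Jordan domain $D$ with Lipschitz boundary, and distinct points $a,b\in\partial D$. We approximate $nD$ by a Jordan domain $D_n$ bounded by a simple black path $\alpha$, a simple white path $\beta$, and two tile sides joining their ends. As curves, $\alpha$ and $\beta$ stay within a bounded distance of the left and right arcs of $n\partial D$ from $na$ to $nb$. Their sites are called \emph{roots}. The Lipschitz condition has the following consequence.
\begin{itemize}
\item[(G)] Two sites of one colour at distance $r$ are joined in $\overline{D_n}$ by a path of that colour of length at most $Cr$. Two boundary points at distance $r$ are joined by an arc of $\partial D_n$ of length at most $C(r+1)$.
\end{itemize}

\subsection{Solvable critical dense polymers}

In each tile of $D_n$, declare one of the two bonds open and the other closed. Draw two arcs parallel to the open bond, joining the midpoints of the sides. Each half-tile along $\alpha$ or $\beta$ carries one arc. There is no closed loop exactly when $\alpha$ and the open black bonds form a spanning tree $T$. Then $\beta$ and the open white bonds also form a spanning tree, and the arcs form a single curve $\eta_n$ running between the two trees. We call it the \emph{Peano curve}. It has four steps per unit area.

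An \emph{environment} assigns a weight $w_e\in[0,\infty]$ to each tile, or equivalently to its black bond $e$. The tile is \emph{free} if $0<w_e<\infty$. Otherwise it is \emph{frozen}, with $e$ open if $w_e=\infty$ and closed if $w_e=0$. We require that some spanning tree respects the frozen tiles, and choose such a tree with probability proportional to
\begin{equation}\label{tree}
\prod_{e\in T,\ e\ \mathrm{free}}w_e .
\end{equation}
This is the model of~\cite{PR,PRV} with a separate spectral parameter $u_e$ in each tile, where $w_e=\tan u_e$.

A \emph{cell} is a cluster of sites connected by open bonds of frozen tiles. Each cell is a tree containing at most one root. The black cells and free tiles form an electrical network, and \eqref{tree} is its weighted spanning tree with the roots identified. The same holds for white cells, with weights $1/w_e$.

\subsection{Self-avoiding walks}

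A white bond is \emph{allowed} if it lies in the open set $D_n$, except possibly for an endpoint at an end of $\beta$. A \emph{walk} $\gamma$ is a self-avoiding path of allowed bonds from the first site of $\beta$ to the last. We assume that these two sites are not trapped: for some closed ball $B\subset D$ and all large $n$, some walk meets $nB$.

A \emph{segment} $\omega$ is a finite directed self-avoiding path in $\Z^2$ with $|\omega|\ge1$ steps. The \emph{medium} is a family $g=(g_\omega)$ of independent uniform variables on $[0,1]$, with shifts $(\tau_zg)_\omega=g_{\omega+z}$. Given strengths $0\le\epsilon_k\le e^{-k^2}$, we set
\begin{equation}\label{saw}
\PP_n(\gamma)=\frac1{Z_n}\,x^{|\gamma|}\exp\Big(\sum_{\omega\subset\gamma}J_\omega\Big),\qquad J_\omega=\epsilon_{|\omega|}\,g_\omega .
\end{equation}
The terms with $|\omega|=1$ are random bond energies, those with $|\omega|=2$ are random bending energies, and so on. The \emph{pure} walk has $\epsilon_k=0$ for all $k$, and then we omit $g$ altogether.

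A \emph{probe} is a segment $\omega$ starting at the origin, together with a function $f$. For the pure walk, $f=1$. Otherwise $f$ is a smooth function of finitely many coordinates of $g$, with $|f|\le1$, which vanishes when $g_\omega$ is near $0$ or $1$. Applying a field $h$ to the probe means adding $hf(\tau_zg)$ to $J_{\omega+z}$ for every $z$. We show in Lemma~\ref{l:free} that the free energy
\begin{equation}\label{pressure}
p(h)=\lim_{n\to\infty}\frac{\log Z_n(h)}{|D|\,n^2}
\end{equation}
exists almost surely and depends neither on $g$ nor on $D$. It is convex. A kink at $h=0$ is a first-order transition.

\subsection{The Manhattan lattice}

Direct all the possible arcs of all the tiles so that black sites lie on their left. They form the Manhattan lattice, whose vertices are the midpoints of tile sides. A \emph{Manhattan walk} is a directed self-avoiding path in $D_n$ with the same endpoints as $\eta_n$, and it has weight $x^{|\gamma|}$. The limit $x\to\infty$ is the homogeneous solvable model.

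\section{Conformal Invariance}\label{s:results}

\subsection{The scaling limit}

Chordal $\SLE_8$ is the Loewner evolution in the upper half-plane driven by $\sqrt8$ times a Brownian motion, carried to $(D,a,b)$ by a conformal map. It is generated by a continuous curve $\eta$. The range of $\eta$ up to any time is the hull at that time, its area is strictly increasing, and it reaches $b$ only at the end~\cite{LSW,RS}. We parametrize $\eta$ by area.

We say that random lattice curves $\gamma_n$ \emph{converge to $\SLE_8$ with density $\theta$} if
\begin{equation}
\big(n^{-1}\gamma_n(\theta n^2t)\big)_{t\ge0}\longrightarrow\big(\eta(t)\big)_{t\ge0}
\end{equation}
in law for the uniform norm. Here $\gamma_n$ takes one step per unit time, and all curves stay at their endpoint once they reach it.

\begin{theorem}\label{t:main}
Let $x>x_c$ and let $0<\epsilon_k\le e^{-k^2}$ for all $k$. There is $\theta>0$ such that, for every $(D,a,b)$ and $(D_n)$ as above and for almost every medium, the walk \eqref{saw} converges to $\SLE_8$ with density $\theta$.
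\end{theorem}

\begin{theorem}\label{t:pure}
The same conclusion holds for the pure walk at every $x>x_c$ at which $p(h)$ is differentiable at $h=0$ for each probe.
\end{theorem}

\begin{theorem}\label{t:man}
For every $x\ge7$, the Manhattan walk converges to $\SLE_8$ with a density $\theta(x)>0$.
\end{theorem}

\subsection{A convergence criterion}

All three theorems are deduced from the following statement, proved in Appendix~\ref{a:criterion}.

\begin{prop}\label{p:crit}
Consider random environments in $D_n$ whose free weights lie in a fixed finite set. Assume the following.
\begin{itemize}
\item[\rm(a)] For all $\ell\ge1$ and all points $z_1,\dots,z_k$ at mutual distances at least $100\ell$,
\begin{equation}\label{small}
\PP\big(\text{each }B(z_i,\ell)\text{ meets a cell of diameter at least }10\ell\big)\le(Ce^{-c\ell})^k .
\end{equation}
\item[\rm(b)] Seen from a uniformly chosen white site, the environment converges in law to an ergodic translation-invariant environment whose law is invariant under quarter turns.
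\end{itemize}
Then $\eta_n$ converges to $\SLE_8$ with density $4$.

Suppose also that lattice curves $\gamma_n$ stay within distance $o(n)$ of $\eta_n$ after reparametrization, and make $(\theta|U|+o(1))n^2$ steps in $nU$ for each square $U\subset D$, both in probability, where $\theta>0$. Then $\gamma_n$ converges to $\SLE_8$ with density $\theta$.
\end{prop}

\section{Reduction to the Solvable Model}\label{s:reduction}

In this section $x>x_c$, and all estimates are uniform in the medium.

\subsection{Local surgery}

Close $\gamma$ by a fixed arc outside $D_n$ which leaves the boundary transversally, and \emph{shade} the plaquettes on its left. A \emph{pattern} in a lattice square is a shading whose interfaces inside the square are disjoint self-avoiding paths with both ends on the boundary. These paths are its \emph{strands}, and they are directed with the shading on their left. The \emph{frame} is the outer layer of plaquettes. Two patterns are \emph{equivalent} if they agree on the frame and their strands pair the ends in the same way.

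A \emph{rung} is a simple curve in $D_n$ which has its two ends, and no other point, on the polymer. A rung of $\gamma$ \emph{separates} two points if the cycle which it forms with $\gamma$ does.

A \emph{switch} is a triple $(P,\tilde P,R)$. Here $P$ and $\tilde P$ are equivalent patterns, and $R$ is the region between two disjoint lattice rungs which join the same two strands of $\tilde P$. The two \emph{states} of the switch are $P$ and the pattern obtained from $\tilde P$ by reversing the shading of $R$. Changing the state reconnects two strands, exactly as changing the state of a tile does. A switch is \emph{allowed} if all three patterns use only allowed bonds.

The next two lemmas are proved in Appendix~\ref{a:surgery}.

\begin{lemma}\label{l:switch}
For every $m$ there is $K>m$ with the following property. Let $y,y'$ lie on the same side of a walk $\gamma$ and be separated by a rung contained in $B(v,m)$. Suppose that $y,y'$ and the ends of $\beta$ lie outside $B(v,K^2)$. Then there is an allowed switch in $B(v,K)$ such that $P$ is the pattern of $\gamma$ and the rungs of the switch separate $y$ from $y'$.
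\end{lemma}

\begin{lemma}\label{l:glue}
There is $L_0$ with the following property. Let $\Lambda\subset D_n$ be a square whose side and distance from $\partial D_n$ are at least $3L_0$. Given a walk $\gamma$ which meets $\Lambda$ and any pattern $P$ in $\Lambda$, there is a walk whose shading agrees with $P$ inside $\Lambda$ and with that of $\gamma$ outside, except within distance $L_0$ of $\partial\Lambda$.
\end{lemma}

Since $\sum k\epsilon_k<\infty$, changing the shading of $j$ plaquettes changes a weight by a factor at most $e^{Cj}$. So for a square of side $L$, the map in Lemma~\ref{l:glue} costs a factor $e^{CL}$, both in weight and in multiplicity.

\subsection{Free energy and holes}

Let $F_\Lambda(h)$ be the logarithm of the total weight of all patterns in $\Lambda$, counting the steps and segments of their strands. Partition the plane into $L\times L$ \emph{blocks}. Among the blocks of $D_n$ at distance at least $5L$ from the boundary, the largest connected family is the \emph{bulk}. As $D$ is Lipschitz, every point of $D_n$ is within $C_1L$ of the bulk for large $L$ and $n$, with $C_1$ independent of $L$.

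\begin{lemma}\label{l:free}
For large $L$, and $n$ large depending on $L$,
\begin{equation}\label{blocks}
\Big|\log Z_n(h)-\sum_{Q\in\mathrm{bulk}}F_Q(h)\Big|\le Cn^2/L .
\end{equation}
The limit \eqref{pressure} exists, and $L^{-2}F_Q(h)\to p(h)$ in $L^1$. There are $h_0,c>0$ such that $F_Q(h)\ge cL^2$ for $|h|\le h_0$ and large $L$.
\end{lemma}

\begin{proof}
The upper bound on $Z_n$ follows by restricting a walk to the blocks, since the rest of $D_n$ has area $O(Ln)$. For the lower bound, start from a walk through the centres of all bulk blocks, and insert arbitrary patterns one block at a time by Lemma~\ref{l:glue}.

The variables $F_Q$ are bounded and finitely dependent. By the law of large numbers, \eqref{blocks} gives \eqref{pressure} and $|L^{-2}\EE F_Q-p|\le C/L$. Subdividing $Q$ into smaller blocks bounds $L^{-2}F_Q$ above by $p+o(1)$ in probability. Together with convergence of the mean, this gives convergence in $L^1$.

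By~\cite[Proposition~3]{DKY}, for $x>x_c$ there is $k$ such that the polygons in $[0,2k+1]^2$ containing the middle bond of each side have total weight $\sum x^{\mathrm{length}}>1$. Following~\cite{DKY}, fill $Q$ with an array of such polygons and join them along a fixed spanning tree of the array, by shading the plaquettes between facing middle bonds. This preserves the total length. Join the result to $\partial Q$ by a shaded strip. As $J_\omega\ge0$, we obtain $F_Q(0)\ge2cL^2$, and the field changes $F_Q$ by at most $C|h|L^2$.
\end{proof}

Call a block \emph{empty} if the walk does not meet it. We need a version of the estimate of~\cite{DKY} for many holes at once.

\begin{lemma}\label{l:holes}
For every $\eps\in(0,\frac12)$ there is $L$ such that, for $|h|\le h_0$ and large $n$, any set $S$ of bulk blocks is empty with probability at most $\eps^{|S|}$.
\end{lemma}

\begin{proof}
Call this probability $\pi(S)$, and suppose that $M=\max_S\pi(S)\eps^{-|S|}>1$. The maximizing set $S$ is not empty. Nor is it the whole bulk, because walks avoiding the bulk have total weight at most $e^{CLn}$, while Lemma~\ref{l:free} gives $Z_n$ a factor $e^{cL^2}$ for each bulk block. So some $Q\in S$ has a neighbour $Q'\notin S$ in the bulk.

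Suppose that $S$ is empty and $Q'$ is not. Let $\Lambda$ be the smallest square concentric with $Q$ which the walk meets. Its side is at most $3L$. Inserting all patterns in $\Lambda$ gains a factor $e^{cL^2-CL}$ and changes the walk only in the set $N$ of $25$ blocks around $Q$. Hence
\[
\pi(S)\le\pi(S\cup\{Q'\})+e^{-cL^2+CL}\,\pi(S\setminus N),
\]
and so $M\le(\eps+e^{-cL^2+CL}\eps^{-25})M$. This is false for large $L$.
\end{proof}

\subsection{The environment of a walk}\label{s:env}

We now take $h=0$. The construction depends on an integer $K$ and a number $q\in(0,1)$, which are chosen in Proposition~\ref{p:cells}.

\begin{enumerate}
\item Given $\gamma$, \emph{pin} each of its segments independently with probability $1-e^{-J_\omega}$. As in the Edwards--Sokal coupling~\cite{ES}, given the pinned segments, $\gamma$ has weight $x^{|\gamma|}$ among the walks containing them.

\item Independently, \emph{mark} each white site $v$ with probability $q$ and give it a uniformly chosen switch in $B(v,K)$. Discard the marks which are within $10K$ of another mark or within $K^2$ of an end of $\beta$. A remaining switch is \emph{active} if it is allowed, its square meets no pinned segment, and the pattern of $\gamma$ is one of its states.

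Let $\mathcal S$ record the pins, the marks, their switches, which of these are active, and the walk outside the active squares. Given $\mathcal S$, the states have weight $x^{|\gamma|}$, subject only to producing no closed loop.

\item Put $\tilde P$ in each active square, with $R$ shaded. Freeze every tile, opening its black bond exactly when both ends are shaded. Two of the four sides of each $R$ now have shaded plaquettes on both sides. Choose one of these at random and close the black bonds crossing it. Then make one of those bonds, chosen at random, free. Its weight is $x^{l-l'}$, where $l$ and $l'$ are the lengths of the states corresponding to $R$ shaded and unshaded.

\item A site is \emph{isolated} if it is not a root and all its bonds are frozen closed. From each isolated site, freeze open one bond which begins a shortest path to a non-isolated site of the same colour, breaking ties at random. The resulting paths are called \emph{hairs}.
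\end{enumerate}

\begin{prop}\label{p:mix}
These steps define an environment. Given $\mathcal S$ and the random choices, the law of $\gamma$ corresponds bijectively to the law \eqref{tree}. The Peano curve follows $\gamma$ within distance $CK$, apart from detours around hairs.
\end{prop}

\begin{proof}
After step 3, opening a free bond connects the two shaded regions adjacent to $R$, and closing it connects the two unshaded ones. So, for any choice of states, the arcs reproduce the curves formed by the polymer, together with one smallest loop around each isolated site. The hairs form a forest in which each tree is attached once to a non-isolated site. Step 4 therefore absorbs the smallest loops and makes no other change of connectivity. Hence the states without closed loops correspond to spanning trees, and the weights agree by the choice in step 3.
\end{proof}

\subsection{The cells are small}

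\begin{prop}\label{p:cells}
For suitable $K$ and $q$, the environment satisfies \eqref{small}.
\end{prop}

\begin{proof}
Call a block \emph{bad} if there is an empty bulk block within distance $C_1L$ of it or a mark within distance $3K$, and \emph{good} otherwise. By (G), a hair ends within $CL$ steps after entering a good block. Take $m$ to be a large multiple of $L$, and take $K$ from Lemma~\ref{l:switch}.

Choosing first $\eps$ in Lemma~\ref{l:holes} and then $q$ small enough, any $j$ given blocks are all bad with probability at most $10^{-3j}$. There are at most $C\ell^28^j$ chains of $j$ distinct, successively touching blocks starting in $B(z,\ell)$. Take $j=\lfloor\ell/L\rfloor$. Since $8\cdot2\cdot10^{-3/2}<1$, the event $A(z)$ that one of these chains is at least half bad has probability at most $Ce^{-c\ell}$. The same count gives the product bound for several distant points $z$.

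Suppose that $A(z)$ fails, $\ell$ is large, and a cell contains a simple path $\Gamma$ from $B(z,\ell)$ to $\partial B(z,3\ell)$. Hairs can occur only at the two ends of $\Gamma$. So $\Gamma$ has at least $c\ell$ bonds which lie in good blocks, are not in hairs, and are at distance at least $100K^2$ from one another and from the ends of $\beta$. Keep the part of $\Gamma$ between the first and last of these bonds. After rerouting inside the active squares, and pushing it slightly off $\gamma$ if it is white, it joins two plaquette centres $y,y'$ on the same side of $\gamma$.

At each of the other selected bonds, take the bond of the opposite colour which crosses it, and follow the hairs from both its ends until they meet $\gamma$. This curve has length less than $m$. It crosses $\Gamma$ exactly once, because open bonds do not cross. The two hairs cannot merge, as they would then enclose $y$ or $y'$. So $\gamma$ has $c\ell$ short, well-spaced rungs in $B(z,4\ell)$, each separating $y$ from $y'$.

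Whenever such rungs exist, fix one family of them as a function of $(\gamma,y,y')$ alone, and fix the corresponding switches from Lemma~\ref{l:switch}. If one of these switches is active, every path of open bonds from $y$ to $y'$ uses its free tile, and $\Gamma$ cannot exist. It remains to bound the probability, given $\gamma$, that none is active.

Give each pair consisting of a $k$-step segment of $\gamma$ and one of its bonds an independent coin with success probability $e^{-k}$. As $1-e^{-J_\omega}\le e^{-k^2}$, we may assume that a segment is pinned only if all its coins succeed. Each bond has no successful coin with probability at least $\prod_k(1-e^{-k})^k>0$, independently of the other bonds. So the chosen switches are activated by independent events of probability at least $c$, depending on marks and coins in $B(z,5\ell)$.

Summing over the $C\ell^4$ pairs $y,y'$ gives a failure probability $Ce^{-c\ell}$, again with the product bound for distant points. At least half of the $z_i$ in \eqref{small} fail in the same one of the two ways, which proves the claim.
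\end{proof}

\section{Uniqueness of the Dense Phase}\label{s:unique}

\subsection{Rounding by the medium}

In two dimensions, quenched disorder rounds first-order transitions in the observables to which it couples. This was predicted by Imry and Ma~\cite{IM} and proved for spin systems by Aizenman and Wehr~\cite{AW}. Lemma~\ref{l:glue} lets us adapt their argument despite the non-local constraint of forming a single curve.

\begin{prop}\label{p:round}
If all $\epsilon_k>0$, then $p$ is differentiable at $0$ for every probe $(\omega,f)$.
\end{prop}

\begin{proof}
Let $\Lambda$ be a large square of side $L$, far from $\partial D_n$. Let $Z^{\rm out}$ be the total weight of the shadings outside $\Lambda$ which come from walks meeting $\Lambda$. By Lemma~\ref{l:holes}, the walk meets $\Lambda$ with probability at least $\frac12$. With Lemma~\ref{l:glue}, this gives
\[
|\log Z_n-F_\Lambda-\log Z^{\rm out}|\le CL
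\]
uniformly in $g$ and $|h|\le h_0$. Only $O(L)$ of the variables $g_{\omega+y}$, $y\in\Lambda$, affect $Z^{\rm out}$, and $|F_\Lambda(h)-F_\Lambda(-h)|\le C|h|L^2$. So, for $h>0$, the difference $\log Z_n(h)-\log Z_n(-h)$ varies by at most $C(L+hL^2)$ as a function of these variables.

Let $\Phi(g)$ be the average of this difference over the domains $D_n-z$, where $z$ runs over the white sites at distance at least $\sqrt n$ from the boundary. Let $\psi_{n,h}(g)$ be the same average of the difference between the probabilities of $\{\omega\subset\gamma\}$ in the fields $h$ and $-h$. For fixed $y$,
\begin{equation}\label{grad}
\frac{\partial\Phi}{\partial g_{\omega+y}}=\epsilon_{|\omega|}\,\psi_{n,h}(\tau_yg)+O(h)+o(1).
\end{equation}
Let $\psi$ be a weak-$*$ limit point of $\psi_{n,h}$ in $L^\infty$, as $n\to\infty$ and then $h\to0$. By convexity,
\begin{equation}\label{kink}
\EE[f\psi]\ge p'(0+)-p'(0-).
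\end{equation}

Fix $t>0$. For $0\le s\le t$, let $g^s$ be obtained from $g$ by adding $sf(\tau_yg)/L$ to $g_{\omega+y}$ for each $y\in\Lambda$. For large $L$ this is a diffeomorphism of the cube of these variables, since $f$ vanishes when $g_\omega$ is near $0$ or $1$. Its Jacobian matrix is $1+sM/L$, where $M$ has bounded norm and dimension $O(L^2)$. Also $\EE\operatorname{tr}M=0$, since $\EE[\partial f/\partial g_\omega]=0$. So the law of $g^s$ has relative entropy
\begin{equation}\label{entropy}
-\EE\log\det(1+sM/L)\le Ct^2
\end{equation}
with respect to that of $g$.

Integrate \eqref{grad} along $g^s$, use the bound on the variation of $\Phi$, and take expectations. For fixed $L$ the law of $g^s$ has a bounded density, so we may pass to the weak-$*$ limit and obtain
\[
\epsilon_{|\omega|}\int_0^t\frac1{L^2}\sum_{y\in\Lambda}\EE\big[f(\tau_yg)\,\psi(\tau_yg^s)\big]\,ds\le C,
\]
with $C$ independent of $t$ and $L$. Approximate $\psi$ in probability by uniformly bounded continuous functions of finitely many coordinates. By \eqref{entropy}, the approximation is also good under the laws of $\tau_yg^s$, uniformly in $y,s,L$. Since $g^s-g\to0$ uniformly, the left side tends to $\epsilon_{|\omega|}\,t\,\EE[f\psi]$ as $L\to\infty$. As $t$ is arbitrary, $\EE[f\psi]\le0$, and \eqref{kink} completes the proof.
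\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:pure}}

In both cases $p$ is differentiable at $0$ for every probe. It suffices to use a countable dense family of probes and rational fields. Fix a medium which satisfies the corresponding laws of large numbers and whose spatial statistics converge to the product law. Let $\nu$ be any limit point of the law of $(g,\gamma)$ seen from a uniformly chosen site. It is translation invariant. We show that it is unique, ergodic and invariant under quarter turns.

\emph{Frequencies.} Let $N_Q$ be the sum of $f(\tau_zg)$ over the translates $\omega+z$ contained in the strands in $Q$, and put $X_Q=N_Q-L^2p'(0)$. Summing over the signs of the $X_Q$ and arguing as for \eqref{blocks},
\[
\log\EE_n\exp\Big(h\sum_Q|X_Q|\Big)\le\frac{Cn^2}L+\sum_Q\max_\pm\big(F_Q(\pm h)-F_Q(0)\mp hL^2p'(0)\big).
\]
Apply Jensen's inequality and average over the position of the grid. Letting $n\to\infty$, $L\to\infty$ and $h\downarrow0$ in this order, Lemma~\ref{l:free} and differentiability give $L^{-2}\nu(|X_Q|)\to0$. So almost every ergodic component of $\nu$ gives $f(g)\mathbf 1_{\omega\subset\gamma}$ the expectation $p'(0)$.

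\emph{A single curve.} Carry the environment and the trees along in the limit. By Proposition~\ref{p:cells}, cell diameters have exponential tails. Logarithmic cutoff functions then have energy tending to zero, so both limiting networks are recurrent. In finite volume, the tree path between two cells is a loop-erased random walk from one to the other~\cite{Wilson}. It leaves $B(0,R)$ with probability at most that of the random walk doing so. The latter is a local function of the environment, and it tends to zero as $R\to\infty$ by recurrence.

Thus both limiting trees are connected. The part of the Peano curve between two of its vertices is enclosed by the corresponding black and white tree paths. By Proposition~\ref{p:mix} and Lemma~\ref{l:holes}, $\gamma$ is $\nu$-almost surely one doubly infinite path.

\emph{Uniqueness.} The event that $\gamma$ contains a given finite set of directed bonds is therefore a countable disjoint union of events $\{\omega\subset\gamma\}$, over the minimal segments containing the set. So the numbers $p'(0)$ determine the ergodic components of $\nu$. Hence $\nu$ is ergodic and independent of the subsequence and of $D$. Rotating a probe by a quarter turn does not change $p$, so $\nu$ is invariant under quarter turns.

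The environment is obtained from $(g,\gamma)$ and an independent field of independent variables by an almost surely continuous rule, which commutes with translations and quarter turns. It therefore satisfies condition (b) of Proposition~\ref{p:crit}. Condition (a) is Proposition~\ref{p:cells}. By the mean ergodic theorem, the steps of $\gamma$ have asymptotic density $\theta=\nu(0\in\gamma)>0$ in every macroscopic square. Propositions~\ref{p:crit} and~\ref{p:mix} now give both theorems.\qed

\subsection{Proof of Theorem \ref{t:man}}

\emph{Vacancies.} Given a Manhattan walk, define $\phi$ on the sites by requiring that, across each tile side, $\phi(\text{black})-\phi(\text{white})$ is $1$ if the midpoint is unvisited and $0$ otherwise. This is consistent because the walk leaves each tile as often as it enters. We normalize $\phi$ to vanish next to the walk, and then it vanishes on the roots. If a black site had $\phi\notin\{0,1\}$, or a white site had $\phi\notin\{0,-1\}$, the same would hold for its four diagonal neighbours, and hence for all sites.

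So the unvisited vertices form disjoint smallest loops around the sites of $I=\{\phi\ne0\}$. Thus Manhattan walks correspond to the tile configurations in which every closed loop is a smallest loop, with weight $x^{-4|I|}$.

A \emph{twig} $\mathsf t$ is a connected set $V$ of non-root sites of one colour, with a spanning tree of $V$ and one bond leaving $V$. Write $|\mathsf t|=|V|$. Its tiles are the at most $4|\mathsf t|$ tiles touching $V$. Let $E_{\mathsf t}$ be the event that the open bonds at $V$ are exactly those of $\mathsf t$. Share the weight $x^{-4|V|}$ equally among the twigs on $V$, and call the result $z(\mathsf t)$.

Opening a uniformly chosen twig on each component of $I$ turns the configuration into a spanning tree. The family $\mathcal T$ of twigs has disjoint tiles, and its law is
\begin{equation}\label{gas}
\pi(\mathcal T)\propto\PP_0\Big(\bigcap_{\mathsf t\in\mathcal T}E_{\mathsf t}\Big)\prod_{\mathsf t\in\mathcal T}z(\mathsf t),
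\end{equation}
where $\PP_0$ is the uniform spanning tree. Given $\mathcal T$, we have the solvable model with the tiles of the twigs frozen and all other weights equal to $1$. The walk is its Peano curve without the detours around twigs.

\emph{Small cells.} Given twigs are all present with probability at most $\prod z(\mathsf t)$. At most $16^{k-1}$ connected sets of $k$ sites contain a given site. So any set $A$ of sites satisfies
\[
\PP(A\subset I)\le(32x^{-4})^{|A|}\Big(1+\sum_{k\ge1}16^{k-1}32^{-k}\Big)^{|A|}=(34x^{-4})^{|A|}.
\]
A long path in a cell gives a proportionally long chain of distinct sites of $I$ at successive distances at most $2$. There are $40$ choices at each step, and $40\cdot34<7^4$. This proves \eqref{small}.

\emph{Uniqueness.} We use a birth and death process, as in~\cite{FFG}. The law \eqref{gas} is reversible when each twig dies at rate $1$, and each twig $\mathsf t$ sharing no tile with $\mathcal T$ is born at rate $z(\mathsf t)\,\PP_0(E_{\mathsf t}\mid\bigcap_{\mathsf s\in\mathcal T}E_{\mathsf s})$. Define a second process $\mathcal T'$ in the same way, but condition $\PP_0$ on the states of a set $F$ of tiles and forbid the twigs which use them. Couple the two processes by matching births and deaths as far as possible, and put
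\[
d=\sum_{\mathsf t\in\mathcal T\triangle\mathcal T'}|\mathsf t|,\qquad
\delta=\sup_e\sum_{\mathsf t\text{ using }e}|\mathsf t|\,z(\mathsf t)\le4\sum_{k\ge1}k\,16^{k-1}x^{-4k}<\frac1{15}.
\]

By a theorem of Feder and Mihail~\cite{FM} (see~\cite[Chapter~4]{LP}), a uniform spanning tree conditioned to contain a bond is, off that bond, stochastically smaller than the tree conditioned to avoid it. All spanning trees have the same size. So conditioning on one tile changes at most two tiles in a suitable coupling.

The tree laws in our two birth rates arise from a common one by conditioning on at most $k=4d+|F|$ tiles in total. They can be coupled to differ in at most $2k$ tiles. Births of twigs using one of the $k$ tiles increase $d$ at rate at most $\delta k$, and other births at rate at most $2\delta k$. Deaths decrease $d$ at rate $d$. In a stationary coupling, $\EE d\le3\delta(4\EE d+|F|)$, and hence $\EE d\le|F|$.

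Now partition the black lattice into $\ell\times\ell$ squares, and let $F$ consist of all tiles which are not interior to a square contained in $D_n$. Then $|F|\le Cn^2/\ell$ for large $n$. Prescribe that $\alpha$ and the open black bonds of $F$ form a spanning tree of $F\cup\alpha$. The squares become independent and identically distributed under $\mathcal T'$, with wired boundaries and a law invariant under quarter turns.

So, for every $\ell$, the pair $(w,I)$ can be coupled with such a block-independent field so that they differ on an expected fraction $C/\ell$ of the lattice. The spatial average of any local function, over a large square placed uniformly in $D_n$, is then within $O(1/\ell)$ in $L^1$ of its mean in the block-independent field. Letting $\ell\to\infty$ shows that the local limit exists, is ergodic and is invariant under quarter turns. It also gives the density of visited vertices, which is positive by the bound on $\PP(A\subset I)$. Proposition~\ref{p:crit} applies.\qed

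\section{Conclusion}\label{s:concl}

We have shown that the conformally invariant limit of solvable critical dense polymers is also the limit of non-integrable polymers in bounded domains. For the square-lattice walk in an arbitrarily weak random medium, this holds throughout the dense phase. For the Manhattan walk it holds without disorder when $x\ge7$.

Smirnov's conjecture for the pure walk is not settled here. On the square lattice, Theorem~\ref{t:pure} reduces it to a property of the free energy. Stiff polymers are expected to order nematically, so we expect that a proof of this property must use the particular weights of the pure walk. Our argument also needs the medium to couple to directed segments of all lengths, and we do not know whether random bond energies alone suffice. Finally, convergence of the curve does not give the finite-size corrections to the strip spectrum computed in~\cite{PRV}. Their universality would require quantitative homogenization.

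\appendix

\section{Proofs of the Surgery Lemmas}\label{a:surgery}

A \emph{region} of a pattern is a component of the open square minus the strands. The following lemma makes room in a region by pulling the other strands away from it. It is close in spirit to the routing theorem of~\cite{RoSe}.

By (G), fix an integer $C_2>4$ such that, for $v\in D_n$ and $r\ge1$, any two points of $B(v,4r)\setminus D_n$ are joined outside $D_n$ within $B(v,C_2r)$.

\begin{lemma}\label{l:retract}
Let $K=C_2r$, and suppose that the ends of $\beta$ lie outside $B(v,K)$. Take a pattern of allowed bonds in $B(v,K)$, a region $U$, and two strands $\sigma_1,\sigma_2$ bordering $U$. There is an equivalent pattern of allowed bonds in which $\sigma_1,\sigma_2$ are unchanged, the region corresponding to $U$ contains $U$, and at most $C$ of the strands bordering it meet $B(v,r)$. Here $C$ does not depend on $r$.
\end{lemma}

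\begin{proof}
For a strand $\sigma$, let $H_\sigma$ be the set of plaquettes on the side away from $U$. These sets are nested or disjoint. Keep every strand with $H_\sigma\subset H_{\sigma_1}\cup H_{\sigma_2}$.

Call a plaquette an \emph{anchor} if it is in the frame or has a side which is not allowed. For an anchor $p\in H_\sigma$, let $d(p,\sigma)$ be the number of strands $\sigma'$ with $p\in H_{\sigma'}\subsetneq H_\sigma$. For each remaining strand, let $H'_\sigma$ be the set of plaquettes of the square within distance $d(p,\sigma)$ of some anchor $p\in H_\sigma$.

Two touching plaquettes are separated by at most one strand, so $H'_\sigma\subset H_\sigma$. The two sets contain the same anchors. Hence the boundary of $H'_\sigma$ inside the square uses only allowed bonds and meets the boundary of the square only at the ends of $\sigma$. It has even degree elsewhere, so it contains a self-avoiding path joining these ends. This is the new strand.

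If $H_{\sigma'}\subsetneq H_\sigma$, then $H'_\sigma$ contains every plaquette touching $H'_{\sigma'}$. If $H_{\sigma'}$ and $H_\sigma$ are disjoint, they do not touch. In both cases the new strands are disjoint, and none enters $U$.

Suppose that a new bordering strand meets $B(v,r)$, and let $p$ be an anchor responsible for this. If $p\notin B(v,3r)$, then $d(p,\sigma)\ge r$ and $H_\sigma$ has at least $r^2$ plaquettes. These sets are disjoint for bordering strands, so this occurs at most $4C_2^2$ times. All the anchors in $B(v,3r)$ lie in one region by the choice of $C_2$, so they account for at most one more strand.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:switch}]
Take $r$ large compared with $m$, and $K=C_2r$. The given rung lies in a region $U$. It joins two different strands, since otherwise its cycle would lie in the square. Apply Lemma~\ref{l:retract}, keeping these strands, and call the result $\tilde P$.

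The side of the closed-up walk containing $U$ is simply connected. So $y$ and $y'$ are reached from $U$ through two definite arcs $I,I'$ of the boundary of the square, and a rung in $U$ separates $y$ from $y'$ exactly when it separates $I$ from $I'$.

The given rung cuts the enlarged region into two parts. By the choice of $C_2$, at most one of them meets $B(v,r)\setminus D_n$. Suppose that the part adjacent to $I$ does not. For each integer $j$ with $m<j\le r$, the circuit $\partial B(v,j)$ separates the given rung from $I$. So one of its arcs is a crosscut of this part separating the rung from $I$. This arc is an allowed lattice rung separating $y$ from $y'$. If $r-m>C^2$, two of these arcs join the same pair of strands, and they bound the required set $R$.
\end{proof}

The same argument \emph{merges} curves. Suppose that a shading has disjoint interfaces, that two different ones meet $B(v,m)$, and that $B(v,K)\subset D_n$ contains no closed one. Some region is bordered by two strands which meet $B(v,m)$ and belong to different curves. Apply Lemma~\ref{l:retract}, keeping these strands. Each circuit $\partial B(v,j)$ meets both, so it contains a rung between bordering strands of different curves. Two such rungs join the same pair, and reversing the shading between them merges two curves.

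\begin{proof}[Proof of Lemma \ref{l:glue}]
Let the \emph{collar} be the five layers of plaquettes surrounding $\Lambda$. Use $P$ inside $\Lambda$, the shading of $\gamma$ outside the collar, and no shading in the collar. An interface vertex of degree four can occur only at an outer corner of the collar, and we remove it by shading the corner plaquette. The interfaces are now a walk and some closed loops, all disjoint. Each of them borders a collar plaquette, because $P$ and $\gamma$ have no closed loops and $\gamma$ crosses the collar.

Shade the middle layer of the collar, leaving a gap of three plaquettes at one corner. This adds one loop. Join to it, by one straight shaded strip of width one each, every curve which borders the inner edge of the collar, or borders the outer edge at distance at least $10$ from the corners. Strips belonging to different curves do not touch, and each strip merges two curves.

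Boundedly many curves remain. Each passes within a bounded distance of a corner of $\Lambda$, and one passes near all four corners. While there is more than one curve, two of them meet $B(v,m)$ for some corner $v$. If $B(v,K)$ contains a closed loop, erase an innermost one. Otherwise merge two curves as above. Then repeat, with $K+1$ in place of $m$. This ends after boundedly many steps, all within a bounded distance of the corners.
\end{proof}

\section{Proof of the Convergence Criterion}\label{a:criterion}

The martingale below is that of~\cite{LSW}. Lemmas~\ref{l:quasi} and~\ref{l:chain} adapt arguments of Schramm~\cite{Schramm}. Lemma~\ref{l:CR} uses the div--curl and two-scale methods of homogenization~\cite{JKO,ZP}. Statements about black sites also hold with the colours exchanged.

\subsection{Energy estimates}

Let $\rho(v)$ be one plus the diameter of the cell of $v$. Fix a ball of radius $\sqrt n$ and a dyadic $\ell\le\log^2n$. Split the points of $\ell\Z^2$ near the ball into $10^4$ families of spacing $100\ell$, each with $M\asymp n/\ell^2$ points. By \eqref{small}, the probability that more than $M\ell^{-9}$ points of a family are within $\ell$ of a cell of diameter at least $10\ell$ is at most $(C\ell^9e^{-c\ell})^{M\ell^{-9}}$. For $\ell$ above a constant this decays faster than any power of $n$. So does the probability of a cell of diameter $\log^2n$. Summing over $\ell$ and over the balls, with probability tending to one,
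\begin{equation}\label{reg}
\sum_{v\in B(z,r)}\rho(v)^8\le Cr^2\qquad\text{for all }z\text{ and all }r\ge\sqrt n .
\end{equation}

Let $\mu$ be the limiting law in (b). Since it is ergodic, the spatial averages of local functions of the environment converge in probability to their $\mu$-expectations. Passing to subsequences, we may assume that the environments are deterministic, satisfy \eqref{reg} and have these limiting averages. Cells then have diameter $O(n^{1/8})$, which is negligible at all the scales used below.

For a function $f$ on black sites which is constant on cells, put $\En(f)=\sum_{e\ \rm free}w_e\,df(e)^2$. Here the bonds of $\alpha$ count as free, with weight $1$. A Lipschitz function is made constant on cells by evaluating it at one site of each. By \eqref{reg}, Lipschitz functions of $z/n$ have bounded energy, and a logarithmic cutoff between radii $r\ge\sqrt n$ and $R\ge2r$ has energy at most $C/\log(R/r)$.

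Let $e$ be a frozen closed black bond. Removing its white bond splits a white cell into two parts, one of which has no root. The increments of $f$ around this part sum to zero. So $|df(e)|$ is at most the sum of $|df|$ over the free bonds around that part. A cell of diameter $\rho$ touches at most $C\rho^2$ tiles, so H\"older's inequality and \eqref{reg} give
\begin{equation}\label{holder}
\|df\|_{\ell^{4/3}(A)}\le Cr^{1/2}\En_A(f)^{1/2},\qquad\|df\|_{\ell^1(A)}\le Cr\,\En_A(f)^{1/2}.
\end{equation}
Here $A$ is any set of bonds in a ball of radius $r\ge\sqrt n$, and $\En_A$ is the energy within distance $Cn^{1/8}$ of $A$. We need two consequences.

\begin{itemize}
\item[(E1)] If $f$ has energy at most $E$ in $B(z,2R)$ and $\sqrt n\le r\le R/4$, then some square lattice circuit about $z$, of radius between $r$ and $R$, has $\sum|df|\le C(E/\log(R/r))^{1/2}$.
\item[(E2)] If $f\le0$ and $f\ge1$ on two connected sets of diameter at least $s$ which meet $B(z,r)$, where $r\ge s\ge\sqrt n$, then $\En(f)\ge cs^2/r^2$.
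\end{itemize}
For (E1), apply \eqref{holder} to the dyadic annulus of least energy. For (E2), note that for each $t\in(0,1)$, the bonds where $f$ crosses $t$ contain a minimal cut between the two sets. Its dual is a loop or a crosscut of $D_n$. By (G), it has diameter at least $cs$ and meets $B(z,Cr)$. Integrating over $t$ gives $\sum_{B(z,Cr)}|df|\ge cs$, and \eqref{holder} applies.

We use the maximum principle in this form: from any cell there is a path to the boundary set along which a harmonic function does not decrease, and one along which it does not increase. With (E1), it shows that harmonic functions of bounded energy are asymptotically equicontinuous in the interior, on the scale $n$.

\subsection{Random walk estimates}

\begin{lemma}\label{l:volt}
There is $\lambda$ with the following property. Let $r\ge\sqrt n$, and let $V$ be the voltage of a unit current from a set $X$ of cells in $B(z,r)$ to a set $Y$ of cells outside $B(z,\lambda^2r)$, with $V(Y)=0$. Then $1\le V\le V(X)-1$ on the cells meeting the annulus $B(z,2\lambda r)\setminus B(z,\lambda r)$.
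\end{lemma}

\begin{proof}
Let $m$ and $M$ be the minimum and maximum on these cells. As the current is one, truncating $V$ to an interval gives a function of energy at most the length of the interval. There is a path from the annulus to $X$ on which $V\ge M$, and one to $Y$ on which $V\le m$. So (E2) gives $c(M-m)^2\le M-m$, with $c$ independent of $\lambda$.

Let $\chi$ be a logarithmic cutoff between radii $2\lambda r$ and $\lambda^2r$. Since $V\le M$ where $\chi$ varies,
\[
1=\sum_ew_e\,d\chi(e)\,dV(e)\le(CM/\log\lambda)^{1/2}.
\]
So $M\ge c\log\lambda$. In the same way $V(X)-m\ge c\log\lambda$. Take $\lambda$ large.
\end{proof}

\begin{lemma}\label{l:beur}
Let $\sqrt n\le r\le R$, and let a connected set of cells meet both $B(v,r)$ and the complement of $B(v,R)$. The random walk from $v$ leaves $B(v,R)$ before hitting this set with probability at most $C(r/R)^c$.
\end{lemma}

\begin{proof}
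Suppose that $R\ge3\lambda^2r$. Apply Lemma~\ref{l:volt} with $X$ the cell of $v$ and $Y$ all the cells outside $B(v,\lambda^2r)$. Let $A$ be a crossing of the annulus inside the given set, and let $u$ be the probability of hitting $A$ before $Y$. The currents $\iota(y)\ge0$ which $u$ sends out of $A$ sum to $\En(u)$. By Green's identity and (E2),
\[
u(v)=\sum_{y\in A}V(y)\,\iota(y)\ge\En(u)\ge c .
\]
Now iterate over $c\log(R/r)$ scales using the Markov property.
\end{proof}

From now on, lengths are divided by $n$. An event depending on a small parameter $r$ is \emph{likely} if its probability tends to one as $n\to\infty$ and then $r\to0$.

For fixed $R>0$, the number of successive displacements by $R$ which the random walk makes before hitting $\alpha$ is tight. To see this, cover $D$ by finitely many balls $B(z,r/2)$ with $r\ll R$. It suffices that each excursion from one of these to distance $R/2$ hits $\alpha$ with probability bounded below. If $\alpha$ meets $B(z,2\lambda^2r)$, use Lemma~\ref{l:beur}. Otherwise apply Lemma~\ref{l:volt} with $X$ all the cells in $B(z,r)$ and $Y$ the root cells. From the annulus, the walk reaches $Y$ before $X$ with probability at least $1/V(X)$, which is at least $cr^2$ by (E2).

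\subsection{Tightness}

The \emph{branch} of a black site is its path to $\alpha$ in the tree. By Wilson's algorithm~\cite{Wilson}, given any earlier branches, it follows the loop-erasure of a random walk stopped on hitting them or $\alpha$.

\begin{lemma}\label{l:quasi}
Let $\Gamma$ be the union of $\alpha$ and the branch of a given site, and fix $R>0$. It is likely that any two points of $\Gamma$ within distance $r$ are joined in $\Gamma$ by a path of diameter at most $CR$.
\end{lemma}

\begin{proof}
Let $t_i$ be the times of the successive displacements of the walk by $R$. Cut its loop-erasure at time $t_i$ into successive pieces of displacement $R$. The total number of pieces, over all $i$, is tight. By Lemma~\ref{l:beur}, the following events are therefore likely.
\begin{itemize}
\item[(i)] After first coming within $2\sqrt r$ of $\alpha$, the walk hits $\alpha$ before moving by $R$.
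\item[(ii)] For each piece $A$ at each time $t_i$, when the walk next comes within $r$ of $A$, it hits $A\cup\alpha$ before moving by $\sqrt r$.
\end{itemize}
By (i) and (G), we need only consider two points $y,y'$ of the branch, in this order. Suppose that between them it visits $y''\notin B(y,10R)$. Let the last visit to $y'$ occur in $[t_i,t_{i+1})$. Then the branch up to $y''$ was already present at time $t_i$, and no point before $y''$ is hit afterwards. So the piece $A$ containing $y$ is not hit, although the walk comes within $r$ of it. By (ii), $A$ is within $2\sqrt r$ of $\alpha$. The later visit to $y''$ contradicts (i).
\end{proof}

\begin{lemma}\label{l:chain}
For every $\delta>0$ there is $\delta'>0$ with the following property. Condition on some branches, fix $r>0$, and let $N$ be a set of sites which is $\delta'r$-dense in $B(z,2r)\cap D$. For large $n$, with probability at least $1-\delta$, every branch from $B(z,r)$ meets $\alpha$, a conditioned branch or a branch from $N$ before moving by $\delta r$.
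\end{lemma}

\begin{proof}
Put $\delta'=2^{-j_0}$ and $N_{j_0}=N$. For $j>j_0$, let $N_j$ be a $2^{-j}r$-net in $B(z,(1+10/j)r)\cap D$. Continue until the spacing is of order $n^{-1/2}$, and at the next level take all the sites. Let $T_j$ be the tree after the branches up to level $j$ are added.

By Lemma~\ref{l:beur}, a walk from $N_{j+1}$ has probability at least $\frac12$ of hitting $T_j$ during each displacement by $C2^{-j}r$, until it has moved by $r/j^2$. So the probability that some branch from $N_{j+1}$ moves by $r/j^2$ before meeting $T_j$ is at most $|N_{j+1}|\exp(-c2^j/j^2)$. Both these probabilities and the numbers $1/j^2$ have small sums for large $j_0$ and $n$.
\end{proof}

Call $z$ \emph{$(r,R)$-sealed} if all the black sites of $B(z,r)$ are connected by the black tree inside $B(z,R)$. Combining the last three lemmas gives the following.
\begin{itemize}
\item[(S)] Fix $R$. If $z$ is a point of $\Gamma$ chosen as a function of $\Gamma$, it is likely that $z$ is $(r,R)$-sealed.
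\end{itemize}
Indeed, by Lemma~\ref{l:quasi}, the points of $\Gamma$ in a small ball $B(z,R')$ are connected within $B(z,R)$. Given $\Gamma$, Lemmas~\ref{l:beur} and~\ref{l:chain} show that for $r\ll R'$ all the branches from $B(z,r)$ meet $\Gamma$ inside $B(z,R')$, with high probability.

In particular, a fixed point $z\in D$ is likely to be sealed for both colours. The black and white tree paths between two vertices of $\eta_n$ enclose the arc between them. So, when $B(z,R)\subset D$:
\begin{itemize}
\item[(S$'$)] It is likely that $\eta_n$ stays in $B(z,R)$ between its first and last visits to $B(z,r)$.
\end{itemize}

\begin{lemma}\label{l:tight}
Parametrized with $4n^2$ steps per unit time, the curves $\eta_n$ are tight for the uniform norm. Every subsequential limit $\hat\eta$ satisfies $|\hat\eta[s,t]|=t-s$ for $0\le s\le t\le|D|$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. Each choice below can be made to succeed with probability arbitrarily close to one. By Lemma~\ref{l:chain}, choose a finite coarse net such that every branch, of either colour, joins a root or a coarse branch before moving by $\eps$. On each coarse branch, and on $\alpha$ and $\beta$, select the points of successive displacement $\eps$. Their number is tight. By (S), choose $r\ll\eps$ so that all are $(r,\eps)$-sealed for their own colour. Finally choose a finite fine net in $D$ such that every branch joins a root or a fine branch before moving by $r/4$. We represent a net point by a nearest vertex of $\eta_n$ and its two adjacent sites.

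We claim that every arc of $\eta_n$ of diameter $500\eps$ contains a point of the fine net. Suppose that one does not. Its black \emph{spine} is the tree path between its first and last black sites, and similarly for white. The arc follows each spine, making complete tours of subtrees on the way. These subtrees contain no fine net site, so they lie within $r/4$ of their attachment points.

Each spine runs down a branch, possibly along the roots, and up a branch. Cutting at these transitions gives at most five subarcs, one of which has diameter at least $100\eps$. On it, the spines cannot both run along roots, since $\alpha$ and $\beta$ are close only near $a$ and $b$. Suppose that the white spine does not.

Take two points of the subarc at distance $100\eps$. Between them is a portion of diameter $80\eps$ which stays $10\eps$ away from both. Along this portion the black spine follows $\alpha$ or a coarse branch, apart from a piece of diameter $2\eps$. So it passes a selected point $z$. At that time the white spine has a bond in $B(z,2r/3)$, and it leaves $B(z,\eps)$ on both sides of this bond. But $z$ is sealed, so the crossing black bond closes a cycle with the black tree inside $B(z,\eps)$. This cycle encloses one of the two sides, a contradiction.

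An arc of diameter $C\eps$ thus visits a fine net point $z$, and leaves $B(z,\eps)$ both before and after. By (S$'$), it covers a ball about $z$ of fixed radius, so its duration is bounded below. This proves tightness.

A limit $\hat\eta$ maps Lebesgue measure to area. By (S$'$), each fixed point of $D$ is almost surely visited only once. So the multiple points have zero area, and $|\hat\eta[s,t]|=t-s$.
\end{proof}

\subsection{The Cauchy--Riemann equations}

Let $H$ be harmonic on black cells. Its current is $j=w\,dH$ on free bonds and zero on frozen closed bonds. Since cells are trees, Kirchhoff's law determines $j$ on the frozen open bonds. The \emph{conjugate} $H^*$ is the function on white sites whose increment across a black bond is its current. It is harmonic on white cells and has the same energy as $H$.

\begin{lemma}\label{l:CR}
There is $\sigma>0$ with the following property. If conjugate pairs of bounded energy converge locally uniformly to $(H,H^*)$ on an open subset of $D$, then $H+iH^*/\sigma$ is holomorphic there.
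\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of pairs $(\vartheta,j)$ of stationary fields on black bonds, in $L^1(\mu)$, with these properties: $\vartheta$ has no curl and vanishes on frozen open bonds; $j$ has no divergence and vanishes on frozen closed bonds; and $j=w\vartheta\in L^2(\mu)$ on free bonds. Write $\bar\vartheta,\bar\jmath\in\mathbb R^2$ for their means. We claim that, for any two elements,
\begin{equation}\label{divcurl}
\mu(\vartheta\cdot j')=\bar\vartheta\cdot\bar\jmath\,'.
\end{equation}

Write $\vartheta=du$, with $u$ vanishing at a fixed site. The ergodic theorem gives \eqref{reg} and an energy bound for $u(n\,\cdot)/n$ on macroscopic balls. So these harmonic functions are asymptotically equicontinuous. Their gradients converge weakly to $\bar\vartheta$, and hence $u(z)=\bar\vartheta\cdot z+o(|z|)$ in lattice units. For a smooth compactly supported $\chi$, summation by parts gives $\sum\chi(z/n)(\vartheta-\bar\vartheta)\cdot j'=o(n^2)$. The ergodic theorem now gives \eqref{divcurl}.

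The left side of \eqref{divcurl} is the energy form, which is symmetric and positive definite on $\mathcal H$. So $\bar\jmath$ is a linear function of $\bar\vartheta$, and this map is symmetric and positive on its domain. Both the map and its domain are invariant under quarter turns. Hence $\bar\jmath=\sigma\bar\vartheta$ on $\mathcal H$ for some $\sigma>0$.

Now let $(H_n,H_n^*)$ be the given pairs, and let $\chi$ be supported in the open set. For a local function $F$ of the environment and a lattice direction $i$, consider
\[
\frac1n\sum_z\chi(z/n)\,dH_n(z,z+e_i)\,F(\tau_zw)
\]
in lattice units, and the same expression with the current in place of $dH_n$. Along a subsequence, these converge for all $F$. By \eqref{holder}, the limits are bounded by $C\|F\|_{L^4(\mu)}$. They are bounded by $C\|F\|_{L^2(\mu)}$ if $F$ vanishes unless the bond is free. So they are represented by stationary fields $(\vartheta,j)$ in $L^{4/3}(\mu)$, square integrable on free bonds.

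A unit shift changes $\chi(z/n)$ by $O(1/n)$, so all the local linear relations pass to the limit and $(\vartheta,j)\in\mathcal H$. Taking $F=1$, the means are $\int\chi\nabla H$ and $\int\chi(\partial_2H^*,-\partial_1H^*)$ in the sense of distributions. The relation $\bar\jmath=\sigma\bar\vartheta$ is thus the weak form of the Cauchy--Riemann equations.
\end{proof}

\subsection{Identification of the limit}

Map $(D,a,b)$ to $(\mathbb H,0,\infty)$ by a conformal map $\varphi$. After a reflection, we may suppose that the black arc goes to the positive half-line. The corresponding maps of the lattice domains can be chosen to converge uniformly in the spherical metric. Let $W_t$ be the Loewner driving function of the image of $\eta_n$, and write its Loewner maps as $G_t(z)=z+2s_t/z+O(z^{-2})$. Stop the curve when it leaves the half-disc of radius $M$.

Over a piece of curve of diameter $\delta$, the increments of $W$ and $s$ are $O(\sqrt{M\delta})$ and $O(M\delta)$ (see~\cite[Section~4.1]{Lawler} and~\cite[Lemma~2.1]{LSW}). So along a subsequence, and in a suitable coupling, $(\eta_n,W,s)$ converges uniformly almost surely. We avoid the countably many $M$ for which the exit times may fail to converge, and use the same letters for the limits. By Carath\'eodory's theorem, the limiting $G_t\circ\varphi$ maps the component $\Omega_t$ of $D\setminus\hat\eta[0,t]$ adjacent to $b$ onto $\mathbb H$. It satisfies Loewner's equation with driving function $W$ and clock $s$.

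Take $\xi\gg M$, and split $\alpha$ at a bond near $\varphi^{-1}(\xi)$. Let $H_n(z)$ be the conditional probability, given $\eta_n[0,t]$, that the branch from $z$ ends beyond this bond. It is a bounded martingale in $t$.

\begin{lemma}\label{l:obs}
Up to the stopping time, $H_n$ converges locally uniformly in $\Omega_t$ to
\begin{equation}\label{obs}
H=1-\frac1\pi\arg\frac{\sqrt{G_t\circ\varphi-W_t}-\sqrt{G_t(\xi)-W_t}}{\sqrt{G_t\circ\varphi-W_t}+\sqrt{G_t(\xi)-W_t}} .
\end{equation}
\end{lemma}

\begin{proof}
Call a site \emph{explored} if it is a root or is adjacent to a vertex of $\eta_n[0,t]$. Call a bond \emph{blocked} if this curve crosses it. Conditioning on the curve freezes the tiles which it has entered. By Wilson's algorithm, $H_n$ is harmonic in the resulting network. It equals $1$ on $\alpha$ beyond the splitting bond and $0$ on all other explored black sites. Its conjugate can be taken to vanish on the explored white sites. It is harmonic on the other white cells, except the one next to the splitting bond.

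Let $\chi$ be a Lipschitz cutoff vanishing near the splitting bond. Let $\chi_0$ be a Lipschitz function equal to the boundary values of $H_n$ on the support of $\chi$. Testing harmonicity against $\chi^2(H_n-\chi_0)$ bounds the energy away from the splitting bond. So $H_n$ and $H_n^*$ are asymptotically equicontinuous in $\Omega_t$.

The estimates \eqref{holder} and (E1) still hold if blocked bonds are omitted. Indeed, in their proof we choose the part of the white cell which has no explored site, and no bond around that part is blocked.

Let $z\in\Omega_t$ have its image close to a point of $(W_t,G_t(\xi))$, and let $\delta$ be its distance from $\partial\Omega_t$. By (E1), choose a circuit about $z$, of radius between $2\delta$ and $\sqrt\delta$, on whose unblocked bonds $H_n$ has total variation at most $C|\log\delta|^{-1/2}$.

Consider the black sites reached from $z$ by unblocked bonds without leaving the square bounded by this circuit. They form a connected set of small diameter in the slit domain. By the classical Beurling estimate, its conformal image is uniformly small. So the only boundary which it touches consists of explored black sites of value $0$. The circuit meets the boundary of the slit domain. Hence each of these sites which lies on the circuit is joined along it, by unblocked bonds, to a site of value $0$. The maximum principle gives $H_n(z)\le C|\log\delta|^{-1/2}$.

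The same argument bounds $1-H_n$ near $(G_t(\xi),\infty)$ and, with the colours exchanged, $|H_n^*|$ near $(-\infty,W_t)$. So subsequential limits exist, and Lemma~\ref{l:CR} applies to them. In the half-plane, Schwarz reflection extends $H$ to a bounded harmonic function on $\mathbb C\setminus[W_t,\infty)$. Its boundary values are $0$ before $G_t(\xi)$ and $1$ after it, so it is \eqref{obs}.
\end{proof}

It follows that \eqref{obs} is a martingale for the stopped limit process at each point $\varphi^{-1}(iy)$ with $y$ large. Multiplying $1-H$ by $\sqrt y$ and letting $y\to\infty$ shows that
\[
\sqrt{G_t(\xi)-W_t}=\sqrt\xi\,\Big(1-\frac{W_t}{2\xi}+\frac{8s_t-W_t^2}{8\xi^2}+O(\xi^{-3})\Big)
\]
is a martingale, with an error uniform up to the stopping time. Let $\xi\to\infty$ and then $M\to\infty$. We find that $W$ and $W^2-8s$ are continuous local martingales until $\hat\eta$ reaches $b$. By the Dambis--Dubins--Schwarz theorem, $W_t=\sqrt8\,B_{s_t}$ for a Brownian motion $B$. So $K_t=D\setminus\Omega_t$ is the hull of an $\SLE_8$ curve $\eta$ at capacity $s_t$. In particular, the area of $K_t$ is continuous in $t$.

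Suppose that $K_t$ contained an open ball disjoint from $\hat\eta[0,t]$. At each earlier time, this ball would be either inside the hull or disjoint from it. That contradicts continuity of the area. Hence $K_t=\hat\eta[0,t]\cap D$, and $|K_t|=t$ by Lemma~\ref{l:tight}.

Parametrize $\eta$ by area. For $t<t'$, both $\eta[t,t']$ and $\hat\eta[t,t']$ contain the nonempty set $K_{t'}\setminus K_t$. Letting $t'\downarrow t$ gives $\hat\eta(t)=\eta(t)$. Since $\eta$ reaches $b$ only at time $|D|$, the curves agree throughout. This proves the first part of Proposition~\ref{p:crit}.

For the second part, keep the coupling and fix $t$. The steps of $\gamma_n$ corresponding to times before $t$ eventually lie in any neighbourhood of $\eta[0,t]$. So their number is at most $(\theta t+o(1))n^2$. In the same way, the remaining steps number at most $(\theta(|D|-t)+o(1))n^2$. The total is $(\theta|D|+o(1))n^2$, so both bounds are sharp. By monotonicity, this holds uniformly in $t$, and $\gamma_n$ converges to $\SLE_8$ with density $\theta$.\qed

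\end{document}
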